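# Negative intermediate curvature on every manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every manifold of dimension $n\ge3$ has a complete metric of negative Ricci curvature in which each tangent 3-space has negative scalar curvature. Within each 3-space, the positive sectional curvature can even be made an arbitrarily small fraction of the negative one. Every $n$-manifold also has a complete metric with $\mathrm{Ric}_k<0$ for $k\ge(3n+7)/4$, and every 4-manifold has one with $\mathrm{Ric}_2<0$. The main new ingredient is topological: in every dimension, some closed hyperbolic manifold embeds in Euclidean space with codimension three.

## I. Introduction

The sectional curvature $K$ can be partially averaged in two standard ways. For orthonormal vectors put
$$\mathrm{scal}_j(e_1,\dots,e_j)=\sum_{a\ne b}K(e_a\wedge e_b),\qquad \mathrm{Ric}_k(v;e_1,\dots,e_k)=\sum_{a}K(v\wedge e_a).$$
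The conditions $\mathrm{scal}_j<0$ and $\mathrm{Ric}_k<0$ get stronger as the index decreases. For $j=2$ and $k=1$ they say that $K<0$, and a complete manifold is then aspherical by the Cartan–Hadamard theorem. For $j=n$ and $k=n-1$ they say that the scalar curvature, respectively the Ricci curvature, is negative. We ask where on these two scales the topological obstructions disappear.

Negative scalar curvature is unobstructed for $n\ge3$, by Aubin [A] and Bland and Kalka [BK]. Gao and Yau [GY], and then Brooks [Br], used hyperbolic geometry to obtain negative Ricci curvature on all closed 3-manifolds.

Lohkamp [L1, L2] proved that every manifold of dimension $n\ge3$ has a complete metric with $\mathrm{Ric}<0$. He first builds a metric on $\mathbb R^n$ that has $\mathrm{Ric}<0$ in a ball and is Euclidean outside. He then distributes copies of it over the manifold.

Later work includes unobstructed conditions involving the Weyl tensor [C], obstructions on tori in the presence of a diameter bound [KS], and extension theorems for $K<0$ on manifolds with boundary [WZ]. We know of no published existence theorem on arbitrary manifolds for $\mathrm{Ric}_{n-2}<0$, or for $\mathrm{scal}_3<0$ with $n\ge4$.

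We settle the question for the first scale, and we cover about a quarter of the second. Lohkamp's local model has no analogue for $\mathrm{Ric}_{n-2}$, so our method is global. As in [GY], we start from a hyperbolic piece inside the given manifold. The difficulty in high dimensions is to find such a piece.

## II. New results

Manifolds are smooth. In the theorems they are connected and have no boundary.

**Theorem 1.** *Let $n\ge3$ and $\varepsilon>0$. Every manifold $M^n$ has a complete metric with $\mathrm{Ric}<0$ such that*
$$\max_{\sigma\subset E}K(\sigma)+\varepsilon\min_{\sigma\subset E}K(\sigma)<0\qquad\text{for every tangent 3-space }E.\tag{$S_\varepsilon$}$$
*If $n\ne3,5$, the metric can be chosen to satisfy $\mathrm{Ric}_{n-2}<0$ as well.*

Condition $(S_\varepsilon)$ forces the minimum to be negative. The curvatures of the three coordinate planes of an orthonormal basis of $E$ add up to at most $2\max K+\min K$. So for $\varepsilon\le1/2$ we get $\mathrm{scal}_j<0$ for all $j\ge3$. By the Gauss equation, every minimal submanifold of dimension at least three then has negative scalar curvature.

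The Cartan–Hadamard theorem shows that we can neither take $\varepsilon=0$ nor replace 3-spaces by planes. In dimension four, Theorem 1 also settles the second scale: every 4-manifold has a complete metric with $\mathrm{Ric}_2<0$.

In high dimensions, $n-k$ may be proportional to $n$.

**Theorem 2.** *If $(3n+7)/4\le k\le n-1$, then every manifold $M^n$ has a complete metric with $\mathrm{Ric}_k<0$.*

Both results rest on an embedding theorem. In general, parallelizable manifolds need arbitrarily large codimension to embed in Euclidean space (see [Hs]). For a large class of aspherical manifolds, the obstructions vanish in a finite cover. A group is *virtually compact special* if a subgroup of finite index is the fundamental group of a compact special cube complex [HW1].

**Theorem 3.** *Let $N^m$, $m\ge3$, be a closed, aspherical, stably parallelizable manifold with virtually compact special fundamental group. Then $N$ has a finite cover $N'$ such that $N'\times\mathbb R^3$ embeds in $\mathbb R^{m+3}$. In particular, for every $m\ge2$ there is a closed hyperbolic $m$-manifold $N'$ with such an embedding.*

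Finally, the local flexibility behind Lohkamp's proof ends exactly at the Ricci curvature.

**Theorem 4.** *Let $M^n$, $n\ge3$, be complete with $\mathrm{Ric}_{n-2}\le0$. If an open subset of $M$ is isometric to the complement of a closed ball in $\mathbb R^n$, then $M$ is flat.*

*Remark.* We do not obtain uniform two-sided Ricci bounds as in [L1]. We also leave open whether every manifold of dimension $n\ge5$ has a complete metric with $\mathrm{Ric}_2<0$. Proposition 7 below reduces this question to one example in each dimension.

## III. The proofs

There are four parts.

1. We prove Theorem 3.
2. By induction on the dimension, we show that one suitable domain in each dimension, called a cap, yields metrics on all manifolds.
3. We construct caps from Theorem 3. This gives Theorems 1 and 2.
4. We prove Theorem 4.

### (1) Embeddings of codimension three

We use the following known results.

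**(a)** A virtually compact special group has a subgroup of finite index that is a retract of a finite index subgroup of a finitely generated right-angled Artin group ([HW1]; see [MZ, §2]).

**(b)** Virtually compact special groups are good in Serre's sense [MZ, §3]. In particular, each cohomology class of positive degree with coefficients $\mathbb Z/p$ vanishes on some subgroup of finite index.

**(c)** Closed arithmetic hyperbolic manifolds of simplest type exist in every dimension, and their groups are virtually compact special [HW2]. Every closed hyperbolic manifold has a stably parallelizable finite cover [Su].

**(d)** If the reduced integral homology groups of a simply connected space are $\mathbb Q$-vector spaces, then so are its homotopy groups, and hence its stable homotopy groups. A simply connected suspension is rationally a wedge of spheres [FHT, §§9, 24].

The last assertion of Theorem 3 follows from the first by (c), and it is clear for $m=2$. The idea of killing torsion obstructions in finite covers comes from the work of Deligne and Sullivan behind [Su]. To apply it to embeddings, we need covers whose sheets can be separated with only two extra coordinates.

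Call a subgroup of a group $G$ *elementary* if it is the preimage of a finite index subgroup under a homomorphism from $G$ to a free group. Call it *reachable* if it is the last term of a finite chain starting at $G$, each term being elementary in the previous one. Both properties are preserved by taking preimages under homomorphisms, and so by intersecting with subgroups.

**Lemma 1.** *Every finite index subgroup $G$ of a finitely generated right-angled Artin group $A$ contains a reachable subgroup of $A$.*

*Proof.* We may assume that $G$ is normal, and we induct on the number of generators. Omitting one generator gives a right-angled Artin group $A'$. The group $A$ is an HNN extension of $A'$, and there is a retraction $r\colon A\to A'$. By induction, $G\cap A'$ contains a reachable subgroup $H'$ of $A'$. Then $H=r^{-1}(H')$ is reachable in $A$.

Let $h\in H$ fix a vertex of the Bass–Serre tree, so that $h=gag^{-1}$ with $a\in A'$. Then $r(g)\,a\,r(g)^{-1}=r(h)\in G$. Hence $a\in G$ and $h\in G$. The quotient of $H$ by the subgroup generated by its vertex stabilizers is free [Se, I.5.4]. Therefore $H\cap G$ is elementary in $H$. ∎

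After passing to a finite cover, we may assume by (a) that $\Gamma=\pi_1N$ is a retract of a finite index subgroup of some $A$. Every finite index subgroup of $\Gamma$ is then the intersection of $\Gamma$ with one of $A$. So it contains a reachable subgroup of $\Gamma$.

Enumerate the finite index subgroups of $\Gamma$ and intersect the corresponding chains successively. This gives $\Gamma=\Gamma_0\ge\Gamma_1\ge\cdots$, where each term is elementary in the previous one, and every finite index subgroup contains some $\Gamma_i$.

Let $N_i$ be the corresponding covers. By (b) and asphericity, $\varinjlim H^j(N_i;\mathbb Z/p)=0$ for all $j>0$ and all primes $p$. The Bockstein sequences show that
$$\varinjlim H^j(N_i;\mathbb Z)\ \text{ is a $\mathbb Q$-vector space for } j>0.\tag{1}$$

The covering $\pi\colon N_{i+1}\to N_i$ is a component of the pullback of a finite cover of a wedge of circles. The latter cover has a map to $\mathbb R^2$ that is injective on fibres, because every permutation comes from a braid. Pulling back and smoothing gives a fibrewise injective map $w\colon N_{i+1}\to\operatorname{int}D^2$. For small $\delta>0$ we obtain an embedding
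$$N_{i+1}\times D^2\to N_i\times\operatorname{int}D^2,\qquad (x,z)\mapsto(\pi(x),\,w(x)+\delta z).\tag{2}$$

Let $\Theta_i=(N_i\times D^2)/(N_i\times S^1)$, which is a simply connected suspension. Collapsing the complement of the image of (2) gives a map $\tau_i\colon\Theta_i\to\Theta_{i+1}$. Under Lefschetz duality $\tilde H_j(\Theta_i)\cong H^{m+2-j}(N_i)$, it induces $\pi^*$. In particular it has degree one in dimension $m+2$.

Fix a stable framing of $N$ and lift it to each $N_i$. The framed manifold $N_i\times D^2$ defines a Pontryagin–Thom class $\rho_i\in\pi^s_{m+2}(\Theta_i)$ of degree one. The differential of (2) is block triangular with diagonal blocks $d\pi$ and $\delta\,\mathrm{id}$, so it preserves the framings up to homotopy. Thus $\tau_{i*}\rho_i=\rho_{i+1}$.

**Lemma 2.** *For large $i$, the stable class $\rho_i$ is represented by a map $\alpha\colon S^{m+2}\to\Theta_i$.*

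*Proof.* Use a cell structure for $N_i$ with a single $m$-cell. Up to homotopy, $\Theta_i=\Theta_i'\cup_{\beta_i}e^{m+2}$, where $\Theta_i'$ is a finite simply connected complex of dimension at most $m+1$. Since $N_i$ is orientable, $\Theta_i'$ and $\Theta_i$ have the same homology in degrees at most $m+1$. Make the maps $\tau_i$ cellular. They have degree one, so they take $\beta_i$ to $\beta_{i+1}$.

By (1), fact (d) applies to the mapping telescope of the $\Theta_i'$. Hence every element of finite order in $\pi_*(\Theta_i')$ or $\pi^s_*(\Theta_i')$ vanishes at some later stage.

Consider the exact sequence
$$\pi_{m+2}(\Theta_i)\to\pi_{m+2}(\Theta_i,\Theta_i')=\mathbb Z\to\pi_{m+1}(\Theta_i').$$
The first map is the degree, and the second sends $1$ to $\beta_i$. By (d), some map $S^{m+2}\to\Theta_0$ has nonzero degree, so $\beta_0$ has finite order. Therefore $\beta_i=0$ for some $i$, and there is a map $\alpha\colon S^{m+2}\to\Theta_i$ of degree one.

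The stable class $\alpha-\rho_i$ has degree zero. So it comes from $\pi^s_{m+2}(\Theta_i')$, which is finite because $\dim\Theta'_i\le m+1$. It too vanishes at a later stage. ∎

*Proof of Theorem 3.* We finish with a surgery argument in the manner of Browder [Bw]. Fix $i$ as in Lemma 2, drop the index, and put $n=m+3\ge6$.

Let $q\colon N\times S^2\to\Theta$ collapse $N\times\{\infty\}$. Frame $N\times S^2$ and $S^{n-1}$ as the boundaries of $N\times D^3$ and $D^n$. In the framed bordism group
$$\Omega^{\rm fr}_{n-1}(\Theta)=\pi^s_{n-1}\oplus\pi^s_{n-1}(\Theta),$$
both $q$ and $\alpha$ represent $(0,\rho)$. So there is a framed bordism $Z\to\Theta$ between them.

Let $P\simeq\Theta$ be the union of the mapping cylinders of $q$ and $\alpha$, with $\partial P=(N\times S^2)\sqcup S^{n-1}$. The space
$$(N\times D^3)\cup P\ \simeq\ (N\times D^3)/(N\times\{\infty\})\tag{3}$$
is contractible. So with $U=(N\times D^3)\sqcup D^n$, the union $S=U\cup_{\partial P}P$ is homotopy equivalent to $S^n$.

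Since $q$ and $\alpha$ have degree one, the Mayer–Vietoris sequence shows that $[S]$ restricts to a fundamental class of $(U,\partial U)$. Cap product with $[S]$ maps the cohomology sequence of $(S,P)$ to the homology sequence of $(S,U)$. By excision and the five lemma, $H^j(P)\cong H_{n-j}(P,\partial P)$. As $P$ is simply connected, $(P,\partial P)$ is a Poincaré pair.

The bordism gives a degree one normal map $Z\to P$ that is the identity on the boundary. The boundary component $S^{n-1}$ and the space $P$ are both simply connected, and $n\ge6$. By Wall's $\pi$–$\pi$ theorem [W, Theorem 3.3], the map is normally bordant, keeping $N\times S^2$ fixed, to a homotopy equivalence of triads
$$(Z';N\times S^2,S')\to(P;N\times S^2,S^{n-1}).$$
By (3), the smooth manifold $(N\times D^3)\cup Z'$ is contractible. Its boundary $S'$ is simply connected, so it is a disc by the $h$-cobordism theorem. Its interior contains $N\times D^3$. ∎

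### (2) From caps to all manifolds

Fix $k\ge2$. Let $\mathcal C$ denote either the condition $\mathrm{Ric}_k<0$, or this condition together with $(S_\varepsilon)$. We use the same $k$ in all dimensions.

A *test* is an orthonormal frame $(v;e_1,\dots,e_k)$ or, if $(S_\varepsilon)$ is included, a 3-space $E$. Its planes are the $v\wedge e_a$, respectively all planes in $E$. In a dimension with no tests, $\mathcal C$ is vacuous.

The condition $\mathcal C$ makes sense for any continuous function $K$ on planes. It is open and scale invariant, it holds if $K<0$, and it is preserved when $K$ is decreased.

We regard a plane $\sigma$ as a unit bivector. For a subspace $V$, we write $\sigma_V$ for its projection to $\Lambda^2V$. This vanishes exactly when $\sigma$ projects to $V$ with rank at most one.

**Lemma 3.** *Let $K$ and $Q\ge0$ be continuous functions on the tangent planes over a compact set. Suppose that $K$ passes every test on all of whose planes $Q$ vanishes. Then $K-\lambda Q$ satisfies $\mathcal C$ for large $\lambda$.*

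*Proof.* For each test, the relevant expression is nonincreasing in $\lambda$ and eventually negative. It is continuous on the space of tests, which is compact. ∎

A *cone* over a closed manifold $\Sigma$ is a metric $dt^2+\varphi(t)^2h$, $t>0$, where $h$ is any metric on $\Sigma$ and $\varphi$ is $\exp$ or $\sinh$. A metric $g$ is *conformally compact* at a boundary $\Sigma$ with collar coordinate $x$ if $x^2g$ extends to a smooth metric on the boundary collar. Cones have this property, with $x=e^{-t}$.

The next lemma is a form of the warping of Farrell and Jones [FJ]; see also [WZ].

**Lemma 4.** *Let $g$ be conformally compact at $\Sigma$. In an arbitrarily small neighbourhood of $\Sigma$, we can change $g$ so that it equals a prescribed cone for large $t$ and has $K<0$ wherever it was changed.*

*Proof.* Write the two metrics as $x^{-2}\bar g_0$ and $x^{-2}\bar g_1$, with $t=-\log x$. Choose a smooth $\chi\colon\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put
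$$\bar g=(1-\chi(t/L))\,\bar g_0+\chi(t/L)\,\bar g_1.$$
In fixed charts, $x\,\partial\bar g$ and $x^2\partial^2\bar g$ are $O(1/L)$ on $\{t\ge L\}$. There the curvature of $x^{-2}\bar g$ is
$$x^2\bar K(\sigma)+x\operatorname{tr}_\sigma\bar\nabla^2x-|dx|^2_{\bar g}=-|dx|_{\bar g}^2+O(1/L).$$
This is negative for large $L$. ∎

The induction carries the following statement.

$(B_j)$ *For every $R$, the sphere $S^j$ has a metric that satisfies $\mathcal C$ and contains an embedded copy of the closed ball of radius $R$ in $\mathbb H^j$.*

For a metric $g_X$ on $X=S^j$, consider on $X\times\mathbb H^{n-j}$ the hyperbolic extension in the sense of Ontaneda [O]:
$$\hat g=\cosh^2r\;g_X+g_{\mathbb H^{n-j}}.$$
Here $r$ is the distance from a point of $\mathbb H^{n-j}$. With $\mathbb H^j$ in place of $X$, this formula describes $\mathbb H^n$.

**Lemma 5.** *If $(B_j)$ holds and $1\le j<n$, then the metrics in $(B_j)$ can be chosen so that $\hat g$ satisfies $\mathcal C$.*

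*Proof.* The warped product formula gives
$$\hat K(\sigma)=\frac{K_X(\sigma_{TX})\,|\sigma_{TX}|^2-(1-|\sigma_{TX}|^2)}{\cosh^2r}-\tanh^2r.\tag{4}$$
For $j=1$ this is $-1$. For $j\ge2$, start with a metric containing a ball of radius $R+1$, and multiply it by $\Lambda^2\ge1$. This divides $K_X$ by $\Lambda^2$. The tests on which $Q=1-|\sigma_{TX}|^2$ vanishes lie in $TX$. By Lemma 3, the numerator in (4) satisfies $\mathcal C$ for large $\Lambda$, and hence so does $\hat K$.

It remains to restore a ball of curvature $-1$. The rescaled ball has the metric
$$\frac{dy^2}{1+\psi(y)}+y^2g_{S^{j-1}},\qquad \psi=y^2/\Lambda^2,\qquad y\le\Lambda\sinh(R+1).$$
A metric of this form has radial curvature $-\psi'/2y$ and tangential curvature $-\psi/y^2$. Replace $\psi$ by a function with $\psi'>0$ for $y>0$ that equals $y^2$ on $[0,\sinh R]$ and is unchanged near the outer end. This is possible because the value there is $\sinh^2(R+1)$. Over the changed region $K_X<0$, so $\hat K<0$ by (4). ∎

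**Lemma 6.** *Assume $(B_j)$ for $1\le j<n$. Let $V$ be a compact $n$-manifold with $\partial V=\partial_-\sqcup\partial_+$, each of whose components meets $\partial_+$. Prescribe cones over $\partial_-$ and $\partial_+$, and a number $T>0$. Then $V\setminus\partial_+$ has a metric satisfying $\mathcal C$ which equals*

- *the first cone on a collar $[T,T+1]\times\partial_-$, where $\partial_-=\{t=T\}$;*
- *the second cone on an end $[T',\infty)\times\partial_+$, for some $T'$.*

*Proof.* The manifold $V$ is obtained from a collar of $\partial_-$ by attaching handles of index less than $n$. Begin with the first cone on $[T,\infty)\times\partial_-$. We attach the handles one at a time, keeping the metric conformally compact at the outgoing boundary $\Sigma$. Lemma 4 then finishes the proof.

A 0-handle is a copy of $\mathbb H^n$. For 1-handles, the following gluing is of Maskit type, as in [WZ].

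Let $1\le j<n$. Let $U\cong S^{j-1}\times D^{n-j}$ be the closed $\pi/4$-neighbourhood of $S^{j-1}$ in $S^{n-1}$. The attaching map identifies a neighbourhood of $U$ with a subset of $\Sigma$. Choose a metric $h$ on $\Sigma$ that is the round one near $U$. By Lemma 4, we may assume that the metric built so far is $dt^2+\sinh^2t\,h$ for $t\ge t_0-1$, with $t_0\ge2$.

Choose $X$ as in Lemma 5, containing a hyperbolic ball $B$ of radius $t_0+1$. Then $(B\times\mathbb H^{n-j},\hat g)$ is a subset of $\mathbb H^n$. In polar coordinates $(t,\xi)$ about its centre, put
$$G=\{t\le t_0\}\cup\{\xi\notin\operatorname{int}U\}\subset\mathbb H^n .$$
If $\varrho$ is the radial coordinate of $\mathbb H^j$, these two sets are
$$\{\cosh\varrho\cosh r\le\cosh t_0\}\qquad\text{and}\qquad\{\sinh\varrho\le\tanh r\}.$$
So $G$ lies in $\operatorname{int}B\times\mathbb H^{n-j}$, and it meets each slice $X\times\{\mathrm{pt}\}$ in a ball concentric with $B$.

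Remove $\operatorname{int}G$ from $X\times\mathbb H^{n-j}$. Remove $(t_0,\infty)\times\operatorname{int}U$ from the manifold built so far. Glue the remaining pieces along
$$(\{t_0\}\times U)\cup([t_0,\infty)\times\partial U).$$
Near this set, both original manifolds coincide with the same open subset of $\mathbb H^n$, and the two pieces lie on opposite sides of it. Hence the glued metric is smooth and satisfies $\mathcal C$.

The metric $\cosh^{-2}r\,\hat g$ is the product of $g_X$ with a round hemisphere. Near the gluing locus, this compactification and the one given by $e^{-t}$ both agree with the Poincaré ball. So the new metric is conformally compact.

By the disc theorem, the complement of a concentric open ball in $X=S^j$ is a disc, with the standard boundary parametrization. The compactified piece we added is therefore $D^j\times D^{n-j}$, attached by the given map up to isotopy. ∎

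**Definition.** A *cap* of dimension $n$ is a compact connected $n$-manifold $W$ that embeds in $\mathbb R^n$, together with a metric $h$ on $\partial W$, having the following property. For all large $T$, there is a metric on $W$ that satisfies $\mathcal C$ and equals $dt^2+e^{2t}h$ on a collar $[T,T+1]\times\partial W$, where $\partial W=\{t=T\}$.

Thus the boundary of a cap is concave, and it can be made arbitrarily large compared with its radius of curvature.

**Proposition 7.** *Suppose that in each dimension $j\le n$, either $\mathcal C$ is vacuous or there is a cap. Then $(B_n)$ holds, and every $n$-manifold has a complete metric satisfying $\mathcal C$.*

*Proof.* We induct on $n$. The vacuous case is trivial, so let $W$ be a cap of dimension $n$.

Let $V$ be a compact connected $n$-manifold, with a cone prescribed on a collar $[T,T+1]\times\partial V$, where $\partial V=\{t=T\}$. Embed $W$ in the interior of $V$. Apply Lemma 6 to $V\setminus\operatorname{int}W$, with $\partial_-=\partial V$ and with the cone $dt^2+e^{2t}h$ over $\partial_+=\partial W$. Cut this cone at a large value of $t$ and glue in $W$. We conclude:

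$(*)$ *The prescribed cone extends to a metric on $V$ satisfying $\mathcal C$.*

With $\partial V=\emptyset$, this treats closed manifolds. With $V=D^n$, $T=R$ and the cone $dt^2+\sinh^2t\,g_{S^{n-1}}$, it gives $(B_n)$.

If $M$ is noncompact, choose disjoint slabs $\Sigma_i\times[0,1]$ around a sequence of regular levels, tending to infinity, of a proper nonnegative function. Apply Lemma 6 to each slab, with $\partial_-=\emptyset$ and $\varphi=\exp$. Cut the ends so far out that the two sides of the slab are at distance at least one.

The remaining pieces of $M$ are compact, and we fill them in by $(*)$. Different cutting levels can be absorbed into $h$. A divergent curve crosses infinitely many slabs, so the metric is complete. ∎

### (3) Construction of caps

We first show how to enlarge the cross-section of a cusp relative to its curvature scale. The construction is related to the warped products used to close torus cusps in [GY, Br, L2].

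Let $(\Sigma,h)$ be closed with $K\le0$, and let $T\Sigma=V_1\oplus\dots\oplus V_l$ be a parallel orthogonal splitting, with $h=\sum h_i$. For a path $p(s)=(p_0,\dots,p_l)$, define $f_i$ by $\dot f_i=-p_if_i$ and $f_i(0)=1$. Consider the metric
$$f_0^2\,ds^2+\sum_{i\ge1}f_i^2h_i .$$
Put $V_0=\mathbb R\partial_s$, and let $\sigma_{ij}$ be the component of $\sigma$ in $V_i\wedge V_j$. Dropping the nonpositive contribution of the curvature of $\Sigma$ from the warped product formula gives
$$f_0^2K(\sigma)\le K_p(\sigma)+\sum_{i\ge1}\dot p_i|\sigma_{0i}|^2,\tag{5}$$
where
$$K_p(\sigma)=\sum_{i\ge1}p_i(p_0-p_i)|\sigma_{0i}|^2-\sum_{1\le i\le j}p_ip_j|\sigma_{ij}|^2.$$

Call $p$ *admissible* if $p_0\ge0$, all other $p_i$ are positive, and $K_p$ satisfies $\mathcal C$. A compact path of admissible vectors, traversed slowly, gives a metric satisfying $\mathcal C$. The constant path $p^*=(0,1,\dots,1)$ gives the cusp $ds^2+e^{-2s}h$.

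Every admissible $p$ is joined to $p^*$ by such a path. Indeed, lowering $p_0$ to zero decreases $K_p$, and $K_p<0$ whenever $p_0=0$ and the other entries are positive.

Define the *gain* of $p$ to be the vector $(p_0-p_1,\dots,p_0-p_l)$. It is the derivative of $(\log(f_i/f_0))_{i\ge1}$.

**Lemma 8.** *Suppose that there are $l$ admissible vectors whose gains form a basis of $\mathbb R^l$ in which $(1,\dots,1)$ has positive coordinates. Then, for all large $T$, the cusp $ds^2+e^{-2s}h$ can be continued beyond $s=0$ to a metric satisfying $\mathcal C$ that ends with a constant multiple of $dt^2+e^{2t}h$, where $t$ decreases from $T+1$ to $T$.*

*Proof.* Fix a slow admissible loop based at $p^*$ that pauses at each of the $l$ vectors. Lengthening a pause by $s'$ adds $s'$ times the corresponding gain to the final value of $(\log(f_i/f_0))_{i\geq 1}$. For large $T$ we can therefore make this value $(T+1,\dots,T+1)$. Then continue with $p^*$ for time one, during which $f_0$ is constant. ∎

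Consequently, a compact domain of $\mathbb R^n$ is a cap if it has a metric satisfying $\mathcal C$ that ends in a cusp to which Lemma 8 applies. The constant multiple is removed by rescaling.

For $0<\delta<1$, let $b^i$ be the vector with $p_0=1$, $p_i=\delta^2$, and all other entries $1+\delta$. Its gain tends to the $i$-th standard basis vector as $\delta\to0$.

**Lemma 9.** *If $2\dim V_i\le k$, then $K_{b^i}$ satisfies $\mathrm{Ric}_k<0$. If $\dim V_i=1$ and $\delta<\varepsilon$, it satisfies $(S_\varepsilon)$.*

*Proof.* Put $P=V_0\oplus V_i$ and $d=\dim V_i$. Inspection of the coefficients gives
$$K_{b^i}(\sigma)\le\delta^2|\sigma_P|^2-\delta^2(1+\delta)(1-|\sigma_P|^2).$$
The sum of $|(v\wedge e)_P|^2$, as $e$ runs through a full orthonormal basis, is $d\,|v_P|^2\le d$. Hence
$$\mathrm{Ric}_k\le\delta^2\big(d-(1+\delta)(k-d)\big)<0.$$
If $d=1$, every 3-space contains a plane orthogonal to $V_i$. On such a plane $K_{b^i}\le-\delta$, while $K_{b^i}\le\delta^2$ on all planes. ∎

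We also need an observation from linear algebra. Let $V$ be a subspace of $\mathbb R^n$ with $\dim V>n-k$, and let $(v;e_1,\dots,e_k)$ be orthonormal. Then
$$(v\wedge e_a)_V=0\ \text{ for all }a\quad\Longrightarrow\quad v\perp V.\tag{6}$$
Otherwise the span of the frame would project onto a line in $V$, which would force $k+1\le n-\dim V+1$.

Let $Y\subset\mathbb R^3$ be the complement of the figure-eight knot in $S^3$, with $\infty$ on the knot. It has a complete hyperbolic metric $g_Y$ with one cusp $ds^2+e^{-2s}h_{\mathbb T}$, $s\ge0$, over a flat torus [T]. We always split the tangent bundle of a flat torus into parallel line fields.

*Proof of Theorem 1.* Take $k=n-1$ if $n=3,5$, and $k=n-2$ otherwise. Let $\mathcal C$ consist of $\mathrm{Ric}_k<0$ and $(S_\varepsilon)$. By Proposition 7, we need a cap in each dimension $3\le j\le n$.

For $j=3$ use $Y$. For $j=4$ use Ivanšić's finite volume hyperbolic manifold, which is the complement of five tori in the standard smooth $S^4$ and has flat 3-tori as cusp cross-sections [I]. In both cases all $V_i$ are lines. By Lemma 9, the vectors $b^i$ with small $\delta$ satisfy the hypothesis of Lemma 8.

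For $j\ge5$, take a closed hyperbolic $N^{j-3}$ from Theorem 3. Then $Y\times N$ embeds in $\mathbb R^j$. The product metric has curvature
$$K^*(\sigma)=-|\sigma_{TY}|^2-|\sigma_{TN}|^2.$$
Each 3-space projects with rank at least two to one of the factors, so $K^*$ satisfies $(S_\varepsilon)$. Both factors have dimension greater than $j-k$, so (6) gives $\mathrm{Ric}_k<0$.

On the end, let $V_1,V_2$ be the torus directions and let $V_3=TN$. The product metric corresponds to $p=(0,1,1,0)$. Raise $p_3$ slowly from $0$ to $1$. The curvature of $N$, which was dropped in (5), contributes $-f_3^{-2}|\sigma_{33}|^2\le-|\sigma_{33}|^2$. Hence $K\le K^*+\dot p_3$, and $\mathcal C$ is preserved. We arrive at a cusp over $\mathbb T^2\times N$.

For $p=(1,2,2,1)$ we have $K_p\le K^*$. So $(1,2,2,1-\eta)$ is admissible for some $\eta>0$. Its gain is $(-1,-1,\eta)$, and
$$(1,1,1)=\eta^{-1}(-1,-1,\eta)+(1+\eta^{-1})(1,0,0)+(1+\eta^{-1})(0,1,0).$$
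For small $\delta$, Lemma 8 therefore applies to this vector together with $b^1$ and $b^2$. ∎

*Proof of Theorem 2.* Let $\mathcal C$ be $\mathrm{Ric}_k<0$. It is vacuous in dimensions at most $k$, and the inequality $4k\ge3n+7$ persists when $n$ is lowered. So it suffices to build a cap of dimension $n$ whenever $n>k$ and $4k\ge3n+7$.

Write $n-3=m_1+\dots+m_4$, with the $m_i$ as equal as possible. Then
$$m_i\ge n-k+1\ge2,\qquad 2m_i\le k.$$
Take closed hyperbolic manifolds $N_i$ of dimension $m_i$ from Theorem 3. Applying their embeddings successively, we embed $Y\times N_1\times\dots\times N_4$ in $\mathbb R^n$.

Choose a smooth function $\psi$ on $Y$ that equals $-s$ on the cusp. There $\nabla^2e^\psi=e^\psi g_Y$. Let $Y_1=Y\setminus\{s>1\}$, and choose a smooth map
$$w\colon Y\to\{x\in\mathbb R^4:\textstyle\sum x_i=0\}$$
that is an embedding on $Y_1$ and vanishes for $s\ge2$. Put $u_i=\psi+w_i$. After multiplying $w$ by a small constant, we have two properties:

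- each $e^{u_i}$ has positive definite Hessian on the cusp;
- on $Y_1$, the differentials $du_1,\dots,du_4$ have no common kernel.

For the second, note that $\sum du_i=4\,d\psi$, so a vector in the common kernel also lies in the kernel of $dw$.

For $L\ge1$ and $\lambda>0$, consider
$$g=g_Y+\lambda^{-1}\sum_ie^{2Lu_i}g_{N_i}.$$
Identify the tangent spaces for different $\lambda$ by rescaling the fibre directions. Then $g$ has curvature $K'-\lambda Q$, where $K'$ does not depend on $\lambda$ and
$$Q(\sigma)=\sum_i e^{-2Lu_i}|\sigma_{TN_i}|^2 .$$

By (6), a frame on whose planes $Q$ vanishes has $v\in TY$. For such a frame, the warped product formula gives
$$\sum_aK'(v\wedge e_a)\le-\sum_ic_i\big(L^2du_i(v)^2+L\,\nabla^2u_i(v,v)\big),\qquad c_i=\sum_a|(e_a)_{TN_i}|^2.$$
The $e_a$ span a subspace of codimension $n-1-k$ in $v^\perp$. Hence
$$2\le m_i-(n-1-k)\le c_i\le m_i.$$
On the cusp, each bracket in the curvature estimate is positive by the first property. On $Y_1$, the second property shows that the right side is at most $-cL^2+CL$, with constants $c,C>0$. Fix $L$ so that this is negative. By Lemma 3, the metric $g$ has $\mathrm{Ric}_k<0$ over $Y\setminus\{s>3\}$ for large $\lambda$.

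For $s\ge2$, the metric corresponds to the admissible vector $(0,1,1,L,L,L,L)$. Move this vector slowly to $p^*$. By Lemma 9, the vectors $b^1,\dots,b^6$ are admissible. So Lemma 8 applies for small $\delta$ and gives a cap. ∎

### (4) Rigidity

*Proof of Theorem 4.* Continuing the radial geodesics of the Euclidean region inwards defines a smooth map $\Phi\colon\mathbb R^n\setminus\{0\}\to M$. Let $r\ge0$ be the least number such that $\Phi^*g$ is Euclidean on $\{|x|>r\}$.

If $r=0$, then all but one of the geodesic rays from a point $\Phi(x)$ are images of straight rays. By completeness the image of $\Phi$ is dense, so $M$ is flat.

Suppose that $r>0$. Near $\{|x|\ge r\}$ the tensor $\Phi^*g$ is a metric. We show that it is flat near each point of the sphere $|x|=r$. The Jacobi equation along the radial geodesics then shows that it is Euclidean on a larger region, which is a contradiction.

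Take normal coordinates $(y,t)$ from the tangent hyperplane at such a point, with $t$ increasing towards the ball. For $t\le\tau_0$, with $\tau_0>0$ small, the metric is $dt^2+|dy|^2+h_t$. Here $h$ has compact support and vanishes for $t\le0$.

Let $a=a(\tau)$ be the $C^2$ norm of $h$ on $\{t\le\tau\}$, so that $a\to0$ as $\tau\to0$. We work on this half-space, with constants independent of $\tau$.

The linearized scalar curvature of a slice is $S=\partial_i\partial_jh_{ij}-\Delta_y\operatorname{tr}h$. Apply $\mathrm{Ric}_{n-2}\le0$ to frames tangent to the slice. With the Gauss equation this gives $S\le Ca^2$. Since $\int S\,dy=0$, it follows that $\int|S|\,dy\le Ca^2$. Integration by parts gives
$$\int|y|^2S\,dy=-2(n-2)\int\operatorname{tr}h_t\,dy,$$
so $|\int\operatorname{tr}h_t\,dy|\le Ca^2$.

The scalar curvature of the full metric is nonpositive and equals $S-\partial_t^2\operatorname{tr}h+O(a^2)$. Therefore
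$$\int_{t\le\tau}(\tau-t)\,|\mathrm{scal}|\,dy\,dt=\int\operatorname{tr}h_\tau\,dy+O(a^2)\le Ca^2.\tag{7}$$

The condition $\mathrm{Ric}_{n-2}\le0$ says that each eigenvalue of the Jacobi operator on $v^\perp$ is at least their sum $\mathrm{Ric}(v,v)$, and this sum is nonpositive. So the curvature tensor satisfies $|\mathrm{Rm}|\le C|\mathrm{scal}|$.

Let $F$ be a coordinate component of $\mathrm{Rm}$, and put $I=\int_{t\le\tau}(\tau-t)|F|$. Compare $F$ with its Taylor polynomial of degree $d$ on cubes of side $\ell\le1$ in the half-space. This gives
$$\|F\|_{C^2}\le C_d\,(\ell^{-n-3}I+\ell^{d-1}).$$
Taking $\ell^{n+3}=I^{1/4}$ and $d$ large, we get $\|F\|_{C^2}\le CI^{3/4}$. By (7), $\|\mathrm{Rm}\|_{C^2}\le Ca^{3/2}$.

Finally, the radial curvature equation is an ordinary differential equation in $t$ for $h$, with zero initial data and a source given by components of $\mathrm{Rm}$. Gronwall's inequality, applied to this equation and to its first two $y$-derivatives, gives $a\le C\|\mathrm{Rm}\|_{C^2}$. Thus $a\le Ca^{3/2}$, and so $a(\tau)=0$ for small $\tau>0$. ∎
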